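# A Delta theorem for all Delta operators, via toppling on polyominoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a positive combinatorial formula for $\Delta_{e_{\gamma_1}}\cdots\Delta_{e_{\gamma_r}}e_n$, for every $\gamma$ and with both $q$ and $t$ generic. It is a sum over doubly labelled parallelogram polyominoes, or equivalently over recurrent sandpile configurations on a complete bipartite graph. A dual formula gives the monomial expansion of $\Delta_fe_n$ for every symmetric function $f$.

## 1. Introduction

Let $\tilde H_\mu$ be the modified Macdonald polynomials, and let $B_\mu=\sum_i t^{i-1}(1+q+\dots+q^{\mu_i-1})$. The Delta operators are defined by
$$\Delta_f\tilde H_\mu=f[B_\mu]\tilde H_\mu,\qquad \Delta'_f\tilde H_\mu=f[B_\mu-1]\tilde H_\mu .$$
Bergeron, Garsia, Haiman and Tesler [BGHT] conjectured that $\Delta_{s_\lambda}e_n$ is Schur positive for every $\lambda$, and Haiman [Ha] proved this geometrically. The problem addressed here is to find a combinatorial formula for $\Delta_fe_n$.

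**Previous results.** With both parameters generic, formulas are known in these cases.

- For $f=e_n$, the shuffle theorem was conjectured in [HHLRU] and proved by Carlsson and Mellit [CM1]. Mellit [Me] proved the case $f=e_n^k$.
- For $\Delta'_{e_k}e_n$ and $\Delta_{h_l}\Delta'_{e_k}e_n$, formulas were conjectured by Haglund, Remmel and Wilson [HRW]. The rise versions were proved by D'Adderio and Mellit [DM] and by Blasiak, Haiman, Morse, Pun and Seelinger [B2]. The valley versions were proved in 2026 by Bai, Gu, Lin, Qiu and Zhang [BG+]. In all these cases $f$ lies in the span of the hook Schur functions.

For general $f$, formulas were known at $t=0$ [HRS, GLRY] and at $t=1$ (Iraci and Romero [IR]). To my knowledge, no positive $q,t$-formula was known even for $\Delta_{e_1}^ke_n$ with $k$ and $n$ arbitrary.

**What is new.** Theorems 1 and 2 give positive formulas for all products $f=e_\gamma$. Theorem 3 treats arbitrary $f$. Corollary 4 gives a positive LLT expansion for every ribbon Schur function $f$, hence for every product of $e$'s and $h$'s. The proofs use neither the shuffle theorem nor the Delta theorems.

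**Method and credit.** Dukes and Le Borgne [DL] identify sorted recurrent configurations on a complete bipartite graph with parallelogram polyominoes, and obtain a $t$-statistic from a canonical toppling order. We use this idea with a slower toppling order. Configurations with the same toppling history are counted by a product of $q$-binomial coefficients, and we identify the sum over histories with a Hecke algebra trace.

Doubly labelled polyominoes come from [ABG]. Scanning vertices in label order comes from [DD+], and [DS] treats sandpiles for the $n\times kn$ grid. The insertion argument follows the schedule formulas of [HS]. The nonsymmetric Hall–Littlewood basis, its Pieri rule and its Cauchy kernel are used as in [B1]. Sums weighted by $q$-automorphism factors appear in [CM2].

**Notation.** Brackets denote plethysm, and $\Omega=\sum_kh_k$. Put $M=(1-q)(1-t)$, $M_n=(1-q^n)(1-t^n)$ and $(y;q)_w=\prod_{j=0}^{w-1}(1-yq^j)$. The indicator of a statement is $\chi(\cdot)$, and $0\in\mathbb N$.

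## 2. Results

### Rows and histories

Fix $r\ge1$. A *site* is a number $\tau=a+\ell/(r+1)$, with *level* $a\in\mathbb N$ and *label* $\ell\in\{1,\dots,r\}$. Put $y_\tau=t^ay_\ell$.

A *row* is a pair $(\tau,S)$, where the *time* $\tau$ is a site or $0$, and $S$ is a finite set of positive integers called *letters*. Let $b=|S|$. The letters, in increasing order, occupy the times $\tau,\tau+1,\dots,\tau+b-1$. The row *covers* $\tau'$ if $\tau<\tau'<\tau+b$.

A *history* $H$ is a finite list of nonempty rows with weakly increasing times. It is *rooted* if exactly one row has time $0$, and *unrooted* if none does. Let $x^H$ be the product of $x_u$ over all its letters $u$.

Let $\operatorname{inv}H$ count the pairs consisting of a letter $u$ at time $\theta$ in row $i$ and a letter $u'>u$ at time $\theta'$ in row $j$ such that
$$(\theta,i)<(\theta',j)<(\theta+1,i)\quad\text{lexicographically.}$$

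For a site $\tau$, let $k=k(\tau)$ be the number of rows of $H$ with time $\tau$, and $w=w(\tau)$ the number covering $\tau$. Put
$$V_\tau(H)=y_\tau^{k}\begin{bmatrix}w+k-1\\k\end{bmatrix}_q(-y_\tau;q)_w .$$
The binomial coefficient is $1$ if $k=0$, and $0$ if $w=0<k$.

### Polyominoes

For $n\ge1$, let $\mathcal P_n$ be the set of lists $P=((\tau_0,S_0),\dots,(\tau_m,S_m))$, $m\geq 0$, of possibly empty rows with $n$ letters in total, where $\tau_0=0$, the other $\tau_i$ are sites, and
$$\tau_i<\tau_{i-1}+b_{i-1}\qquad(1\le i\le m).\tag{1}$$
Here $b_i=|S_i|$. Write $a_i,\ell_i$ for the level and label of $\tau_i$.

These lists are doubly labelled parallelogram polyominoes. Put $d_0=1$ and $d_i=b_0+\dots+b_{i-1}-a_i$, and let row $i$ span $[d_i-1,\,b_0+\dots+b_i]$. This gives a polyomino in an $n\times(m+1)$ box with $m+n+\sum a_i$ cells. The letters label the east steps of the lower path and increase along each run. The $\ell_i$ label the north steps of the upper path, except the first, and decrease along each run.

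Let $H(P)$ be the list of nonempty rows of $P$ sorted by time, keeping ties in their original order. Define $x^P=x^{H(P)}$, $y^P=\prod_{i\ge1} y_{\ell_i}$, and
$$\operatorname{area}P=\sum_{i\ge1}a_i,\qquad \operatorname{cov}P=\#\{i<j:\text{row $j$ covers }\tau_i\},$$
$$\operatorname{dinv}P=\operatorname{cov}P+\operatorname{inv}H(P).$$

**Theorem 1.** For $n\ge1$,
$$\sum_{\gamma\in\mathbb N^r}y^\gamma\,\Delta_{e_\gamma}e_n[X]
=\sum_{P\in\mathcal P_n}q^{\operatorname{dinv}P}t^{\operatorname{area}P}x^Py^P
=\sum_{\substack{H\text{ rooted}\\ n\text{ letters}}}q^{\operatorname{inv}H}x^H\prod_\tau V_\tau(H).\tag{2}$$
For $\Delta'_{e_\gamma}$ in place of $\Delta_{e_\gamma}$, restrict the middle sum to those $P$ in which, for every empty row $i$ of level $0$, some row $j>i$ covers $\tau_i$.

**Example.** Take $n=r=2$ and the coefficient of $y_1y_2$. A root with two letters contributes $(1+t)^2s_{11}$. A root with one letter, followed by a one-letter row at time $1/3$ or $2/3$, contributes $(1+q)(s_2+qs_{11})$ or $(1+t)(s_2+qs_{11})$ respectively. The total is
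$$(2+q+t)s_2+(1+2q+2t+q^2+qt+t^2)s_{11}=\Delta_{e_1}^2e_2 .$$

### The sandpile form

Consider $K_{m+1,n}$, with a sink and $m$ other *top* vertices, and $n$ *bottom* vertices. Give the non-sink top vertices labels in $\{1,\dots,r\}$, and give the bottom vertices letters. We consider stable configurations up to permuting the non-sink vertices on each side. We require vertices of equal height on the same side to carry different labels or letters.

Let the top heights be $n-d_i$, with $d_1\le\dots\le d_m$ and ties ordered by decreasing label. Let $S_k$ be the set of letters on bottom vertices of height $m-k$. By Dhar's criterion, a configuration is recurrent exactly when toppling the sink makes every vertex topple once. As in [DL], this means $d_i\le b_0+\dots+b_{i-1}$ for all $i$. So the recurrent configurations are precisely the elements of $\mathcal P_n$.

Topple the sink at time $0$, counting it as top toppling number $0$, and continue as follows.

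1. Top toppling number $k$, at time $\tau$, makes the vertices of $S_k$ unstable. They topple in increasing order of letters at times $\tau,\tau+1,\dots$, the first one immediately.
2. At a site $\tau$ with label $\ell$, first perform the bottom topplings already scheduled for time $\tau$. Then, as long as some top vertex with label $\ell$ is unstable, topple the highest one.

Let $\operatorname{delay}P$ be the sum of the levels at which the non-sink top vertices topple. Let $\operatorname{res}P$ be the sum of their heights immediately after their own topplings. Let $H'(P)$ list the nonempty sets $S_k$ with their release times.

**Theorem 2.** The expression (2) also equals
$$\sum_{P\in\mathcal P_n}q^{\operatorname{res}P+\operatorname{inv}H'(P)}\,t^{\operatorname{delay}P}x^Py^P .$$

### Arbitrary $f$

Let $\mathcal P_n^*$ be the set of lists $((\tau_1,S_1),\dots,(\tau_n,S_n))$ of rows at sites, with any number of letters, such that $\tau_1<1$ and (1) holds for $i\ge2$. Use the same statistics as in Theorem 1.

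The *shape* $Q$ of a list records only the pairs $(\tau_i,b_i)$. It determines $\operatorname{area}$, $\operatorname{cov}$ and the $y$-monomial. The sum
$$G_Q=\sum_{P\text{ of shape }Q}q^{\operatorname{inv}H(P)}x^P$$
is a vertical-strip LLT polynomial. Such polynomials are symmetric and Schur positive [HHLRU], and their $e$-coefficients lie in $\mathbb N[q-1]$ by D'Adderio's theorem [D].

**Theorem 3.** For every symmetric function $f$, with $Y=y_1+\dots+y_r$,
$$(\Delta_fe_n)[Y]=\sum_{Q\text{ a shape in }\mathcal P_n^*}q^{\operatorname{cov}Q}t^{\operatorname{area}Q}\,\langle G_Q,\omega f\rangle\,y^Q .$$
Every term has nonnegative coefficients when $f$ is Schur positive.

Call a shape in $\mathcal P_n$ *standard* if $r=m$ and its labels are $1,\dots,m$ in some order. Let $\operatorname{Des}Q$ be the set of $k$ such that label $k+1$ precedes label $k$ when the rows are ordered by $(a_i,i)$. Let $R_D$ be the ribbon Schur function of degree $m$ with descent set $D$, so that $R_\varnothing=h_m$.

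**Corollary 4.**

(a) For every $D\subseteq\{1,\dots,m-1\}$,
$$\Delta_{\omega R_D}e_n=\sum_{Q\text{ standard},\ \operatorname{Des}Q=D}q^{\operatorname{cov}Q}t^{\operatorname{area}Q}G_Q .$$

(b) If $f$ is a product of ribbon Schur functions, for example $f=e_\gamma h_\delta$, then $\Delta_fe_n$ is $e$-positive after the substitution $q\mapsto1+q$.

(c) The monomial coefficients of $\Delta_{m_\gamma}e_n$ lie in $\mathbb N[q-1,t]$.

Iraci and Romero [IR] conjecture $e$-positivity of this kind for a family that also involves Theta operators. We do not prove that full conjecture.

## 3. Grouping by history

We first prove that the three combinatorial sums in Theorems 1 and 2 agree.

Fix a rooted history $H$ and a site $\tau$. Consider a sequence of $w=w(\tau)$ *runs*. Each run consists of any number of nonempty items followed by at most one empty item. An item has weight $y_\tau q^j$ if $j$ runs follow its own. The total weight of the sequences with $k(\tau)$ nonempty items is
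$$[\xi^{k(\tau)}]\prod_{j=0}^{w-1}\frac{1+q^jy_\tau}{1-q^jy_\tau\xi}=V_\tau(H).\tag{3}$$
We show that in both models an object with history $H$ amounts to an independent choice of such a sequence at each site.

**Polyominoes.** Build $P$ by inserting rows in increasing order of time. By (1), a maximal consecutive group of rows with time $\tau$ must be inserted directly after one of the $w$ rows covering $\tau$. Only the last row of the group may be empty. The row after the group has a smaller time, so it imposes no condition. Conversely, deleting all rows of largest time preserves (1).

The order of the nonempty inserted rows is prescribed by $H$. Each inserted row adds to $\operatorname{cov}$ the number of covering rows to its right. This gives (3), and hence the second equality in (2).

For $\mathcal P_n^*$ the argument is the same, except that $H$ is unrooted and sites of level $0$ have an extra slot at the start of the list. Thus $w(\tau)$ is replaced by
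$$w^+(\tau)=w(\tau)+\chi(\tau<1).\tag{4}$$

**Sandpiles.** An untoppled top vertex of initial height $n-d$ is unstable once $d$ bottom vertices have toppled. Let $\tau$ have label $\ell$. Since the end of the previous inspection of label $\ell$, or since the start if $\tau<1$, exactly one bottom vertex has toppled for each row covering $\tau$. So $w$ new values of $d$ have been reached.

Scan these values in increasing order. Each is of one of three kinds:

- no vertex with label $\ell$ has this value;
- one does, and it releases an empty set;
- one does, and it releases a nonempty set, which adds one more value to the scan.

Cutting the scan after each value of the first two kinds gives $w$ runs. A vertex whose run is followed by $j$ others has $j$ grains left after toppling. This again gives (3).

Conversely, any choice of scans determines the pairs $(d_i,\ell_i)$ and the sequence $(S_k)$. The resulting stable configuration follows the chosen scans. All its vertices therefore topple, so it is recurrent.

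It remains to identify the sum over histories with the Delta operators.

## 4. Two Pieri rules

Let $L_N=\mathbb Q(q)[z_1^{\pm1},\dots,z_N^{\pm1}]$, with polynomial subring $L_N^+$. Put $Z=\sum z_i$ and $Z^*=\sum z_i^{-1}$. Let $\sigma_i$ exchange $z_i$ and $z_{i+1}$. The Demazure–Lusztig operators
$$T_i=1-\frac{1-qz_i/z_{i+1}}{1-z_i/z_{i+1}}\,(1-\sigma_i)\tag{5}$$
satisfy the braid relations and $(T_i-1)(T_i+q)=0$. They give an action of the Hecke algebra $\mathcal H_N$ that commutes with multiplication by symmetric Laurent polynomials. They preserve both $L_N^+$ and $\mathbb Q(q)[z_1^{-1},\dots,z_N^{-1}]$.

For $a\in\mathbb Z^N$, put $E_a=T_\sigma z^\lambda$, where $\lambda$ is the decreasing rearrangement of $a$ and $\sigma$ is the shortest permutation with $\sigma\lambda=a$. The Hecke relations give
$$T_iE_a=\begin{cases}E_{\sigma_ia}&a_i>a_{i+1},\\ E_a&a_i=a_{i+1},\\(1-q)E_a+qE_{\sigma_ia}&a_i<a_{i+1}.\end{cases}\tag{6}$$
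At $q=1$ we have $E_a=z^a$, so the $E_a$ with $a\in\mathbb N^N$ form a basis of $L_N^+$. Since $E_{a+(1,\dots,1)}=z_1\cdots z_NE_a$, all the $E_a$ form a basis of $L_N$. Write $\mathbf 1_I$ for the indicator vector of $I$.

**Lemma 5.**
$$\prod_i(1+xz_i)\,E_a=\sum_Ix^{|I|}q^{\#\{i<j:\ a_i=a_j,\ i\in I,\ j\notin I\}}E_{a+\mathbf 1_I}.$$

*Proof.* Let $U$ be the operator defined by the right side. We claim that $U$ commutes with $T_i$.

Fix $I$ outside $\{i,i+1\}$. The contribution of pairs other than $(i,i+1)$ then depends only on the multisets of entries in positions $i,i+1$ before and after the step. So we may take $N=2$. Only the coefficient $U_1$ of $x$ needs checking, and by the quadratic relation we may assume $a_1\ge a_2$. After a shift, $a=(d,0)$.

For $d=0$, the element $U_1E_{0,0}=qE_{1,0}+E_{0,1}$ is fixed by $T_1$. For $d\ge1$,
$$T_1U_1E_{d,0}=T_1(E_{d+1,0}+E_{d,1})=E_{0,d+1}+E_{1,d}=U_1T_1E_{d,0}.$$
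This proves the claim, so it suffices to prove the lemma for weakly decreasing $a$.

In that case $E_{a+\mathbf 1_I}$ is $z^a$ times a product, over the blocks of equal entries of $a$, of the polynomials $E$ indexed by the restrictions of $\mathbf 1_I$. So we may take $a=0$.

The coefficient of $x^k$ in $U(1)$ is fixed by every $T_i$, hence symmetric by (5). It is squarefree, so it is a multiple of $e_k$. Each $E_{\mathbf 1_I}$ equals $\prod_{i\in I}z_i$ plus monomials with smaller index sum. Hence $z_{N-k+1}\cdots z_N$ has coefficient $1$. ∎

For $a\le c$ componentwise, define, with intervals taken in $\mathbb Z$,
$$\kappa(a,c)=\sum_{i<j}\bigl|[a_i,c_i]\cap(a_j,c_j]\bigr|,$$
$$w_i=\#\{j<i:a_j\le a_i<c_j\}+\#\{j>i:a_j<a_i\le c_j\}.$$

**Lemma 6.** Degree by degree in $z$,
$$\Omega[(1-v)Z^*]\,E_c=\sum_{a\le c}q^{\kappa(a,c)}\prod_{i:\,a_i<c_i}(1-vq^{-w_i})\,E_a .$$

*Proof.* Put $DE_c=\sum_{a\le c}q^{\kappa(a,c)}E_a$. By Lemma 5, divided by $z_1\cdots z_N$, the coefficient of $E_a$ in $\prod_i(1-v/z_i)\,DE_c$ is
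$$\sum_{J\subseteq\{i:\,a_i<c_i\}}(-v)^{|J|}q^{\kappa(a+\mathbf 1_J,c)+\#\{i<j:\ i\notin J,\ j\in J,\ a_i=a_j+1\}}.$$
In passing from $\kappa(a,c)$ to $\kappa(a+\mathbf 1_J,c)$, the pair $i<j$ loses
$$\chi(i\in J,\ a_j<a_i\le c_j)+\chi(j\in J,\ a_i\le a_j+1\le c_i)-\chi(i,j\in J,\ a_i=a_j+1).$$
The exponent of $q$ is therefore $\kappa(a,c)-\sum_{i\in J}w_i$, and the sum over $J$ is the stated product.

If $a\ne c$, the index $i$ with $a_i<c_i$ and $(a_i,i)$ least has $w_i=0$. Setting $v=1$ thus gives $\prod_i(1-1/z_i)\,D=1$. So $D$ is multiplication by $\Omega[Z^*]$, and the lemma follows. ∎

Now put
$$F=\prod_{u,i}(1+x_uz_i)\cdot\Omega[(1-v)Z^*].$$
For an operator $A$, let $A_{aa}$ be the coefficient of $E_a$ in $AE_a$.

Given sets of letters $S_1,\dots,S_N$, put $c_i=a_i+|S_i|$ and list $S_i$ as $u_i(a_i)<\dots<u_i(c_i-1)$. Define
$$\operatorname{inv}=\sum_{i<j}\Bigl(\#\{m:u_i(m)<u_j(m)\}+\#\{m:u_j(m-1)<u_i(m)\}\Bigr),$$
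counting only comparisons in which both letters exist.

**Lemma 7.**
$$F_{aa}=\sum_{S_1,\dots,S_N}x^Sq^{\operatorname{inv}}\prod_{S_i\ne\varnothing}(q^{w_i}-v)\prod_{S_i=\varnothing}q^{w_i}.$$

*Proof.* Apply Lemma 5 with $x_1,x_2,\dots$ in turn, and let $S_i$ record the steps that raise coordinate $i$. Then return from $c$ to $a$ by Lemma 6.

Put $u_j(a_j-1)=-\infty$ and $u_j(c_j)=+\infty$. On the way up, a pair $i<j$ gains a factor $q$ for each $m\in[a_i,c_i)\cap[a_j,c_j]$ with $u_j(m-1)<u_i(m)<u_j(m)$. The indicator of this condition is
$$\chi(u_j(m-1)<u_i(m))+\chi(u_i(m)<u_j(m))-1.$$
Summing over $m$ gives the pair's contribution to $\operatorname{inv}$, plus
$$\chi(a_i\le a_j<c_i)-\bigl|[a_i,c_i)\cap[a_j,c_j)\bigr|.$$
The pair's contribution to $\kappa$ is
$$\bigl|[a_i,c_i)\cap[a_j,c_j)\bigr|+\chi(a_j<a_i\le c_j).$$
Adding over all pairs gives $\operatorname{inv}+\sum_iw_i$, as required. ∎

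## 5. A trace that counts histories

We use these standard facts [GP]. The algebra $\mathcal H_N$ is split semisimple over $\mathbb Q(q)$. Its simple modules $V^\lambda$ restrict to Young subalgebras $\mathcal H_\alpha$ by the Littlewood–Richardson rule. We index them so that $T_i=1$ on $V^{(N)}$.

The generators $T_i'=T_i+q-1$ have eigenvalues $q$ and $-1$. Steinberg's formula for the generic degrees [GP, §10.5] says that the coefficient of the identity in $h\in\mathcal H_N$, in the basis $T'_\sigma$, is
$$(1-q)^N\sum_{\lambda\vdash N}s_\lambda\Bigl[\frac1{1-q}\Bigr]\operatorname{tr}(h\mid V^\lambda).\tag{7}$$

Let $A$ be a family of operators on the $L_N^+$ commuting with $\mathcal H_N$. In traces, only the degree-preserving part of $A$ is used. Define
$$\mathcal T(A)=\sum_{N\ge0}\sum_{\lambda\vdash N}s_\lambda\Bigl[\frac Y{1-q}\Bigr]\operatorname{tr}\bigl(t^{\deg}A\mid\operatorname{Hom}_{\mathcal H_N}(V^\lambda,L_N^+)\bigr).$$
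This is symmetric in $Y$, and its coefficients are power series in $t$.

**Lemma 8.** Split $1,\dots,N$ into consecutive blocks of sizes $\alpha_1,\dots,\alpha_r$. Then
$$[y^\alpha]\,\mathcal T(A)=\sum_a\frac{t^{|a|}A_{aa}}{\prod_{\ell,m}(q;q)_{\nu_{\ell,m}}}.$$
Here $a\in\mathbb N^N$ is weakly increasing in each block, and $\nu_{\ell,m}$ is the multiplicity of $m$ in block $\ell$.

*Proof.* By the restriction rule, the left side is
$$\sum_{\lambda^\ell\vdash\alpha_\ell}\ \prod_\ell s_{\lambda^\ell}\Bigl[\frac1{1-q}\Bigr]\operatorname{tr}\Bigl(t^{\deg}A\ \Big|\ \operatorname{Hom}_{\mathcal H_\alpha}\bigl(\textstyle\bigotimes_\ell V^{\lambda^\ell},L_N^+\bigr)\Bigr).$$
By (6), $L_N^+$ is the direct sum of the modules $\mathcal H_\alpha E_a$ over the stated vectors $a$. Only the diagonal blocks of $A$ contribute to the traces.

Let $\iota=\sum_\sigma T'_\sigma/\prod[\nu_{\ell,m}]_q!$, summed over the stabilizer of $a$ in the Young subgroup. This is an idempotent. By (6), $T'_\sigma E_a$ is a power of $q$ times $E_{\sigma a}$ for every $\sigma$ in the Young subgroup. So $E_a\mapsto\iota$ identifies $\mathcal H_\alpha E_a$ with $\mathcal H_\alpha\iota$.

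The diagonal block of $A$ is then right multiplication by some $h\in\iota\mathcal H_\alpha\iota$. The coefficient of the identity in $h$ is $A_{aa}/\prod[\nu_{\ell,m}]_q!$. The trace of this block on the multiplicity space of a simple module is the trace of $h$ on that module. Apply (7) to each tensor factor. ∎

Let $\pi:L_N\to L_N^+$ be the projection that kills $E_a$ when $a\notin\mathbb N^N$. By (6), it commutes with $\mathcal H_N$.

**Proposition 9.** With $Y=y_1+\dots+y_r$,
$$\Omega[-Y/M]\,\mathcal T(\pi F)=\sum_{H\text{ unrooted}}q^{\operatorname{inv}H}x^H\prod_\tau\left(y_\tau^{k(\tau)}(y_\tau;q)_{w(\tau)}\prod_{i=0}^{k(\tau)-1}\frac{q^{w(\tau)+i}-v}{1-q^{i+1}}\right).\tag{8}$$

*Proof.* Combine Lemmas 7 and 8. An index $i$ in block $\ell$ gives a row $(\tau_i,S_i)$ with level $a_i$ and label $\ell$. The nonempty rows, sorted by $(\tau_i,i)$, form a history $H$.

Because $a$ is weakly increasing in each block, the statistic $\operatorname{inv}$ of Lemma 7 is $\operatorname{inv}H$, and
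$$w_i=w(\tau_i)+\#\{j<i:\tau_j=\tau_i,\ S_j\ne\varnothing\}.$$

Fix $H$ and a site $\tau$. Its $k$ nonempty rows contribute $y_\tau^k\prod_{i<k}(q^{w+i}-v)$. Interleaving $e$ empty rows among them contributes $y_\tau^eq^{we}\begin{bmatrix}k+e\\k\end{bmatrix}_q$. Dividing this last factor by $(q;q)_{k+e}$ and summing over $e$ gives
$$\frac1{(q;q)_k}\,\Omega\Bigl[\frac{q^wy_\tau}{1-q}\Bigr].$$
Finally, $\Omega[-Y/M]=\prod_\tau\Omega[-y_\tau/(1-q)]$, and $\Omega[(q^w-1)y_\tau/(1-q)]=(y_\tau;q)_w$. ∎

## 6. The trace and Macdonald polynomials

We use three classical facts [M1, Chapter VI; GHT].

**(F1) Cauchy identity.** There are scalars $c_\mu$ with $\Omega[-WX/M]=\sum_\mu c_\mu\tilde H_\mu[W]\tilde H_\mu[X]$.

**(F2) Difference operators.** The polynomial $\tilde H_\mu[(t-1)(\xi_1+\dots+\xi_p)]$ is a multiple of $P_\mu(\xi;q,t^{-1})$. It vanishes if $\mu$ has more than $p$ parts. Otherwise it is an eigenfunction of
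$$\sum_Iu^{|I|}t^{\binom{|I|}2}\prod_{i\in I,\,j\notin I}\frac{\xi_i-t\xi_j}{\xi_i-\xi_j}\prod_{i\in I}(\xi_i\mapsto q\xi_i)$$
with eigenvalue $\prod_{i=1}^p(1+uq^{\mu_i}t^{i-1})$.

**(F3) Macdonald–Koornwinder duality.** The product $\tilde H_\mu[1-u]\,\tilde H_\lambda[1-u+uMB_\mu]$ is symmetric in $\lambda$ and $\mu$.

Define
$$\Psi(W,X,Y)=\Omega[WX/M]\sum_\mu c_\mu\tilde H_\mu[W]\tilde H_\mu[X]\,\Omega[-YB_\mu].$$

**Proposition 10.** $\ \Omega[Y/M]\,\Psi(W,X,Y)=\mathcal T\bigl(\pi\,\Omega[-XZ-WZ^*]\bigr)$.

We compute both sides as constant terms in $z$, denoted $\operatorname{CT}$. Denominators are expanded in powers of $q$ and $t$. For blocks of sizes $\alpha$, put
$$K_\alpha=\prod_{\text{blocks }I}\frac1{|I|!}\det\Bigl(\frac1{1-tz_i/z_j}\Bigr)_{i,j\in I}\ \prod_{\substack{i<j\\\text{different blocks}}}\Omega[-Mz_i/z_j].$$
Let $O_k$ act on $\tilde H_\mu[W]$ by the scalar
$$e_k\Bigl[\frac{1-MB_\mu}{1-t}\Bigr]=e_k\Bigl[\sum_{i\ge1}q^{\mu_i}t^{i-1}\Bigr].$$

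The next lemma is a form of the known integral representation of Macdonald's operators; compare [BC].

**Lemma 11.** $\ O_{\alpha_1}\cdots O_{\alpha_r}\Omega[-WX/M]=\Omega[-WX/M]\,\operatorname{CT}\bigl(K_\alpha\,\Omega[-XZ-WZ^*]\bigr)$.

*Proof.* First let $r=1$. It suffices to take $X$ finite and $W=(t-1)(\xi_1+\dots+\xi_p)$, with $p$ arbitrary, the $\xi_j$ small and generic, and $0<q,t<1$. Put
$$g(z)=\Omega[-Xz],\qquad\phi(z)=\Omega[-W/z]=\prod_j\frac{z-t\xi_j}{z-\xi_j}.$$
The shift $\xi_i\mapsto q\xi_i$ multiplies $\Omega[-WX/M]$ by $g(\xi_i)$. By (F2), $\sum_ku^kO_k$ therefore multiplies it by
$$\prod_{i\ge p}(1+ut^i)\ \sum_Iu^{|I|}t^{\binom{|I|}2}\prod_{i\in I,\,j\notin I}\frac{\xi_i-t\xi_j}{\xi_i-\xi_j}\prod_{i\in I}g(\xi_i).\tag{9}$$

The generating series of the constant terms is the Fredholm expansion of $\det(1+uA)$. Here $A$ is the trace-class operator on the Hardy space $H^2$ of the unit disc that sends $f$ to the nonnegative-power part of $g(z)\phi(z)f(tz)$.

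The subspace $\prod_j(z-t\xi_j)H^2$ is invariant, and on it $A$ is conjugate to $h\mapsto t^pg(z)h(tz)$. This map is triangular and contributes $\prod_{i\ge p}(1+ut^i)$.

On the quotient, use the coordinates $f(t\xi_i)$. Subtracting the principal parts at the poles $\xi_j$ gives
$$(Af)(t\xi_i)=\sum_j\frac{g(\xi_j)\operatorname{Res}_{\xi_j}\phi}{\xi_j-t\xi_i}\,f(t\xi_j).$$
By Cauchy's determinant, the principal minors of this matrix give the terms of the sum in (9). This proves the case $r=1$.

For general $r$, note that $\Omega[-WX/M]\,\Omega[-WZ^*]=\Omega[-W(X+MZ^*)/M]$. Apply the case $r=1$ repeatedly, starting with the last block. Replacing $X$ by $X+MZ^*$ produces the factors between different blocks. ∎

Let $\varepsilon_\alpha\in\mathcal H_\alpha$ be the idempotent projecting onto the subspace where every generator $T_i$ of $\mathcal H_\alpha$ acts by $-q$.

**Lemma 12.** For symmetric $G\in L_N$, we have $\operatorname{tr}(\varepsilon_\alpha t^{\deg}\pi G\mid L_N^+)=\operatorname{CT}(K_\alpha G)$.

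*Proof.* Put
$$\delta(z)=\prod_{i<j}\frac{1-z_i/z_j}{1-qz_i/z_j},\qquad C(\zeta,z)=\frac{\prod_{i<j}(1-q\zeta_i/z_j)}{\prod_{i\le j}(1-\zeta_i/z_j)},$$
with $C$ expanded in $\zeta$. We claim that
$$(\pi f)(\zeta)=\operatorname{CT}\,f(z)C(\zeta,z)\delta(z).\tag{10}$$

If $f$ is a polynomial, taking the constant term in $z_1$ sets $z_1=\zeta_1$, and the remaining factors with $i=1$ cancel. Induction then gives (10).

It remains to show that $\operatorname{CT}(E_a\,g\,\delta)=0$ when $a\notin\mathbb N^N$ and $g$ is a polynomial in the $z_i^{-1}$. For decreasing $a$ this holds because only negative powers of $z_N$ occur. By (5), $T_i$ is self-adjoint for the pairing $\operatorname{CT}(fg\delta)$, since $\delta$ without its $(i,i+1)$ factor is $\sigma_i$-invariant. As $T_i$ preserves polynomials in the $z_j^{-1}$, the vanishing extends to all such $a$. This proves (10).

The trace is therefore
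$$\operatorname{CT}\Bigl(G\,\delta\cdot\bigl(\varepsilon_\alpha C(t\zeta,z)\bigr)\big|_{\zeta=z}\Bigr),$$
where $\varepsilon_\alpha$ acts on $\zeta$. The product of the factors between different blocks is symmetric within each block. Together with the corresponding factors of $\delta$, it gives $\prod\Omega[-Mz_i/z_j]$.

Now restrict $C$ and $\delta$ to one block of size $k$. The Hecke antisymmetrizer is $\varepsilon=\delta^{-1}\operatorname{Alt}/[k]_q!$, where $\operatorname{Alt}=\sum_\sigma\operatorname{sgn}(\sigma)\sigma$ [M2, §5.5]. Moreover,
$$\operatorname{Alt}_\zeta C(\zeta,z)=\delta(z)^{-1}\det\Bigl(\frac1{1-\zeta_i/z_j}\Bigr).$$
Indeed, after multiplication by $\prod_{i,j}(1-\zeta_i/z_j)$, both sides are alternating polynomials of degree less than $k$ in each $\zeta_i$. They are thus proportional. Multiplying the displayed identity by $\prod_i(1-\zeta_i/z_i)$ and setting $\zeta=z$ shows that the factor is $1$.

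The block therefore contributes $\delta^{-1}\det\bigl(1/(1-tz_i/z_j)\bigr)/[k]_q!$. Under $\operatorname{CT}$ we may average over permutations of the block. The average of $\delta^{-1}$ is $[k]_q!/k!$ [M1, III (1.4)]. This gives $K_\alpha$. ∎

*Proof of Proposition 10.* It suffices to check the identity at $Y=-(1-q)(u_1+\dots+u_r)$ for all $r$. At this value, $\Omega[Y/M-YB_\mu]$ is the eigenvalue of $\sum_\alpha(-u)^\alpha O_{\alpha_1}\cdots O_{\alpha_r}$. The restriction rule gives
$$\mathcal T(A)=\sum_\alpha(-u)^\alpha\operatorname{tr}(\varepsilon_\alpha t^{\deg}A).$$
Now compare Lemmas 11 and 12. ∎

## 7. Proof of Theorems 1 and 2

Take $W=v-1$. By Propositions 9 and 10, the right side of (8) is $\Psi(v-1,X,Y)$ with every $x_u$ replaced by $-x_u$. Replace every $y_\ell$ by $-y_\ell$ as well, and take the coefficient of $v-1$ in the expansion at $v=1$.

On the algebraic side we use
$$\Omega[(1-v)X/M]=1+(1-v)\sum_{n\ge1}\frac{p_n}{M_n}+O\bigl((1-v)^2\bigr).\tag{11}$$

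On the combinatorial side, the earliest time $\tau_*$ of a nonempty history has $w(\tau_*)=0$. To first order, its factor is $(v-1)y_{\tau_*}^k/(1-q^k)$, where $k=k(\tau_*)$. Earlier sites have factor $1$, and each later site has factor $V_\tau(H)$ at $v=1$. Hence
$$\sum_{n\ge1,\ \gamma\ne0}y^\gamma\Delta_{e_\gamma}\frac{(-1)^{n-1}p_n}{M_n}
=\sum_{\substack{H\ne\varnothing\\\text{unrooted}}}q^{\operatorname{inv}H}x^H\,\frac{y_{\tau_*}^{k(\tau_*)}}{1-q^{k(\tau_*)}}\prod_{\tau>\tau_*}V_\tau(H).\tag{12}$$

Apply (12) with one extra label, and take the coefficient of the first power of its variable $y_0$. The left side becomes
$$U=\sum_{n\ge1,\ \gamma\in\mathbb N^r}y^\gamma\Delta_{e_\gamma}\Delta_{e_1}\frac{(-1)^{n-1}p_n}{M_n},$$
wherever the extra label lies in the order.

The statistics of a history depend only on the relative order of the sites and their integer translates. So we may place the extra sites in either of two ways.

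- If the extra label is smallest, put its sites at the times $a=0,1,2,\dots$, with weights $t^ay_0$.
- If it is largest, put them at the times $a=1,2,\dots$, with weights $t^{a-1}y_0$.

In the first description, the terms that take $y_0$ from a positive time thus sum to $tU$. The remaining terms take $y_0$ from time $0$. Since $w(0)=0$, they have exactly one row at time $0$, with factor $1/(1-q)$. Therefore
$$MU=\sum_{H\text{ rooted}}q^{\operatorname{inv}H}x^H\prod_\tau V_\tau(H).\tag{13}$$

Setting $y=0$ leaves only the histories consisting of a root. This recovers the known identity
$$M\Delta_{e_1}\frac{(-1)^{n-1}p_n}{M_n}=e_n.\tag{14}$$
Substituting (14) into (13) shows that the outer expressions in (2) are equal. Together with Section 3, this proves (2) and Theorem 2.

Passing from $\Delta$ to $\Delta'$ divides the generating function by $\prod_\ell(1+y_\ell)$. The root covers every site of level $0$, so this division removes the numerator factor with $j=0$ in (3) at each such site. That factor accounts for an empty row whose time is covered by no row to its right. This proves the last assertion of Theorem 1. ∎

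## 8. Proof of Theorem 3

**Duality.** Write
$$\Omega[-uYB_\mu]=\Omega[(1-u)Y/M]\ \Omega[-Y(1-u+uMB_\mu)/M],$$
and expand the last factor by (F1). Then (F3) shows that $\Psi(1-u,X,uY)$ is symmetric in $X$ and $Y$. By homogeneity it equals $\Psi(u^{-1}-1,uX,uY)$. Hence $\Psi(v-1,X,Y)$ is symmetric in $X$ and $Y$.

Use this symmetry in Proposition 10 and extract coefficients in $X$. For every $f$ we obtain
$$\Omega[-vY/M]\ \mathcal T\bigl(\pi f[Z]\,\Omega[(1-v)Z^*]\bigr)=\Delta_f\,\Omega[(1-v)Y/M],\tag{15}$$
where $\Delta_f$ now acts on $Y$.

**A boundary term.** Multiplication by $Z$ preserves $L_N^+$ and raises degree by one. Cyclicity of the trace gives $\mathcal T(Z\pi F)=t\,\mathcal T(\pi ZF)$. Hence
$$(1-t)\,\mathcal T(\pi ZF)=\mathcal T\bigl(\pi Z(1-\pi)F\bigr).\tag{16}$$

A diagonal entry on the right of (16) comes from sequences $a\to c\to a-\mathbf 1_{\{\rho\}}\to a$ with $a_\rho=0$. The last step has weight $1$ by Lemma 5.

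Let $\kappa$ and $w_i$ refer to the pair $(a,c)$. Put $\varphi_i=1-vq^{-w_i}$ if $c_i>a_i$, and $\varphi_i=1$ otherwise. Put $\varphi_i^+=\varphi_i+(q-1)\chi(a_i=0)$.

Lowering $a_\rho$ to $-1$ makes $w_\rho=0$. For each $i<\rho$ with $a_i=0$, it increases both $\kappa$ and $w_i$ by one. Nothing else changes. By Lemma 6, the weights of the middle step sum to
$$(1-v)q^\kappa\sum_{\rho:\,a_\rho=0}\ \prod_{i<\rho}\varphi_i^+\prod_{i>\rho}\varphi_i
=\frac{1-v}{q-1}\,q^\kappa\Bigl(\prod_i\varphi_i^+-\prod_i\varphi_i\Bigr).$$

Replacing $\varphi_i$ by $\varphi_i^+$ amounts to replacing $w_i$ by $w_i+\chi(a_i=0)$ in Lemma 7. Let $\mathcal T^+$ be the sum in Lemma 8 with these modified entries. Then (16) becomes
$$\mathcal T^+=\mathcal T(\pi F)-\frac M{1-v}\,\mathcal T(\pi ZF).$$

**Conclusion.** Multiply by $\Omega[-vY/M]$ and let $v\to1$. By (15), (11) and (14), the right side tends to
$$\sum_{n\ge0}(-1)^n\sum_\gamma x^\gamma(\Delta_{e_\gamma}e_n)[Y].$$
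By the proof of Proposition 9, the left side tends to the right side of (8) at $v=1$, with $w$ replaced by $w^+$. Replace each $y_\ell$ by $-y_\ell$ and use (4). This gives
$$\sum_\gamma x^\gamma(\Delta_{e_\gamma}e_n)[Y]=\sum_{P\in\mathcal P_n^*}q^{\operatorname{dinv}P}t^{\operatorname{area}P}x^Py^P .$$
By the dual Cauchy identity, the left side is $\sum_\lambda s_{\lambda'}[X]\,(\Delta_{s_\lambda}e_n)[Y]$. Pairing with $\omega f$ in $X$ proves the theorem. ∎

## 9. Proof of Corollary 4

Standardize the labels of $P\in\mathcal P_n$ by numbering rows $1,\dots,m$ in increasing order of $(\ell_i,a_i,i)$.

Suppose a strict inequality in (1), or in the definition of $\operatorname{cov}$, fails because of an equality. Then the corresponding condition still fails after standardization. All strict comparisons are preserved, and ties in $\operatorname{inv}$ are already broken in this order. So standardization preserves membership in $\mathcal P_n$, in both directions, and preserves all the statistics.

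The labellings with a given standardization $Q$ have generating function the fundamental quasisymmetric function $F_{\operatorname{Des}Q}[Y]$. Theorem 1 therefore gives
$$\sum_{\lambda\vdash m}s_{\lambda'}[Y]\,\Delta_{s_\lambda}e_n=\sum_{Q\text{ standard}}q^{\operatorname{cov}Q}t^{\operatorname{area}Q}\,F_{\operatorname{Des}Q}[Y]\,G_Q .$$
For a symmetric function, the coefficient of $F_D$ is its scalar product with $R_D$ [Ge]. This proves (a).

The involution $\omega$ permutes the ribbon Schur functions, and a product of two ribbons is a sum of two ribbons. So (b) follows from (a) and [D].

Finally, $\langle G_Q,\omega m_\gamma\rangle$ is the coefficient of $e_\gamma$ in $G_Q$. So (c) follows from Theorem 3 and [D]. ∎
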